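\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\pa}{\partial}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\kos}{/\!\!/}

\title[Parallel copies and the chord conjecture]{Parallel copies and new cases of\\ Arnold's chord conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Arnold's chord conjecture, for every contact form and every closed Legendrian submanifold, in two classes of contact manifolds of arbitrary dimension. The first consists of the boundaries of Weinstein domains whose mod $2$ wrapped Floer cohomology is finite over a finitely generated subalgebra of symplectic cohomology. It contains the cosphere bundles of all tori, all homotopy spheres, and all compact homogeneous spaces. The second consists of the Liouville fillable contact manifolds which admit a positive loop of contactomorphisms, for example all Brieskorn manifolds. In this class we also bound the length of the shortest chord independently of the Legendrian submanifold. Both proofs use parallel copies of the Legendrian submanifold, which can be pulled arbitrarily far apart if there are no chords.
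\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}
Let $Y$ be a closed $(2n-1)$-manifold with a co-oriented contact structure. Let $\alpha$ be a contact form for this structure and write $R_t$ for its Reeb flow. A {\em Reeb chord of length $T>0$} of a Legendrian submanifold $\Lambda\subset Y$ is a flow segment $R_t(x)$, $0\le t\le T$, with both endpoints on $\Lambda$. Arnold's {\em chord conjecture} \cite{Ar} asserts that every non-empty closed Legendrian submanifold has a Reeb chord, for every choice of $\alpha$.

Hutchings and Taubes proved the conjecture in dimension three \cite{HT}. In higher dimensions Mohnke proved it for boundaries of subcritical Stein domains \cite{Mo}, and Zhou extended this to boundaries of Liouville domains with vanishing symplectic cohomology \cite{Zh}. These are the general cases recorded in the recent paper \cite{HSW}. Most other results restrict the Legendrian submanifold. They treat standard spheres \cite{Ci}, boundaries of exact Lagrangian submanifolds \cite{Ri}, aspherical submanifolds in the presence of a dilation \cite{Zh}, and conormal lifts in cosphere bundles \cite{BCS}.

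An arbitrary Legendrian submanifold bounds no exact Lagrangian submanifold, so wrapped Floer cohomology does not apply to it directly. Ekholm \cite{Ek} met a related difficulty, boundary bubbling, in relative Symplectic Field Theory. His remedy was to replace $\Lambda$ by several copies, parallel along the Reeb flow, and to treat them as distinct pieces. Invariants are then built from the chords and disks which run between the pieces. We too use parallel copies, together with one observation: if $\Lambda$ has no chords, then the links $\Lambda\cup R_t\Lambda$ are Legendrian isotopic for {\em all} $t>0$. The Floer theory of copies which are very far apart is therefore the same as that of copies which are very close. We show that this is often impossible.

Fix a field $\K$. For a Weinstein domain $X$, let $\W(X)$ denote its wrapped Fukaya category over $\K$, with morphism groups $HW^\ast$. The symplectic cohomology $SH^\ast(X)\cong HH^\ast(\W(X))$ acts centrally on these groups. We say that $X$ is {\em finite over its centre} if there is a finitely generated subalgebra $R\subset HH^\ast(\W(X))$ such that $HW^\ast(L,L')$ is a finitely generated $R$-module for all $L,L'$ in some generating collection of objects.

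\begin{thm}\label{t:centre}
Let $X$ be a Weinstein domain which is finite over its centre, with coefficients in $\K$. Let $\Lambda\subset\pa X$ be a non-empty closed Legendrian submanifold. If $\operatorname{char}\K\ne2$, assume that $\Lambda$ is oriented and spin. Then $\Lambda$ has a Reeb chord for every contact form.
\end{thm}

Theorem \ref{t:centre} is proved in Section \ref{S:proofs}. Its hypothesis holds trivially when $SH^\ast(X)=0$. It also holds for many domains with non-zero symplectic cohomology.

\begin{cor}\label{c:examples}
Every non-empty closed Legendrian submanifold $\Lambda\subset Y$ has a Reeb chord, for every contact form, in the following cases.
\begin{itemize}
\item[(a)] $Y$ is the cosphere bundle of a closed manifold $Q$, and some finite cover of $Q$ is homotopy equivalent to a homogeneous space of a compact connected Lie group.
\item[(b)] $Y$ is the contact boundary of a smooth affine log Calabi--Yau variety, and $\Lambda$ is oriented and spin.
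\end{itemize}
\end{cor}

Case (a) includes tori and all flat manifolds, homotopy spheres and their free quotients, compact Lie groups, and Grassmann, Stiefel, and flag manifolds. It puts no condition on the topology or the Maslov class of $\Lambda$.

The second main result needs only a Liouville filling and is quantitative. A contact isotopy $\phi_s$ is {\em positive} if its Hamiltonian $h_s=\alpha(\dot\phi_s)\circ\phi_s^{-1}$ is positive.

\begin{thm}\label{t:loop}
Let $Y$ be the boundary of a Liouville domain and let $\alpha$ be any contact form on $Y$. Suppose that $\phi_s$, $s\in\R/\Z$, is a positive loop of contactomorphisms of $Y$ based at the identity, with Hamiltonian $h_s$. Then every non-empty closed Legendrian submanifold of $Y$ has a Reeb chord of length at most
$$
2\int_0^1\max_Y h_s\,ds.
$$
\end{thm}

Theorem \ref{t:loop} is proved in Section \ref{S:proofs}. The loop need not be contractible and need not extend over the filling. In particular, if a Liouville fillable contact manifold has one contact form with periodic Reeb flow, then the chord conjecture holds for all of its contact forms. Examples are Brieskorn manifolds and boundaries of complements of smooth ample divisors.

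We outline the proof of Theorem \ref{t:centre}. Suppose that $\Lambda$ has no chords, and join two copies of $X$ along $\Lambda$. The resulting Weinstein domain $X'$ contains a Lagrangian cylinder $U=\Lambda\times\R$ whose ends are two parallel copies of $\Lambda$. The absence of chords has two consequences: $HW^\ast(U,U)=H^\ast(\Lambda)$, and every central element of $\W(X)$ lifts to $\W(X')$. Hence suitable polynomials in the generators of $R$ act as zero on $U$. Their Koszul complexes have finite dimensional cohomology in $\W(X)$, and Calabi--Yau duality then shows that $HW^\ast(L,U)$ is finite dimensional for every $L$. This contradicts a theorem of Ganatra \cite{Ga2}. We share with \cite{Ek} the use of parallel copies, not the spectral sequence constructed there. Disks with two positive punctures enter through the duality and through the copairing on which \cite{Ga2} rests.

The closest earlier work is the appendix of Hu, Shende, and Wang \cite{HSW}. It relates the chord conjecture to a cogeneration property of wrapped Fukaya categories and recovers the case of vanishing symplectic cohomology. Products of $\Lambda$ with plane curves are due to Mohnke \cite{Mo}. The plan of doing surgery along a chordless Legendrian submanifold appears in \cite{Ci,HT}. The finiteness condition and the Koszul objects come from the theory of support varieties \cite{SS,BIK}. Positive loops were related to vanishing of Floer cohomology in \cite{CCD,CHK}. We also recall recent work on further special cases by Bro\'ci\'c--Cant and by Shelukhin, possibly including the cosphere bundle of $T^3$. We have not been able to consult it and claim no priority for such individual cases. The general conjecture remains open. For example, our results do not cover cosphere bundles of hyperbolic manifolds.

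In Section \ref{S:copies} we compute the Floer cohomology of parallel copies. In Section \ref{S:join} we join two copies of the filling and lift central elements. Section \ref{S:finite} treats the finiteness condition, and Section \ref{S:proofs} assembles the proofs. Appendix \ref{A:flows} contains two constructions of contact isotopies. Appendix \ref{A:wrapped} states the known results on wrapped Fukaya categories that we use, labelled (W1)--(W7).

\section{Floer cohomology of parallel copies}\label{S:copies}
This section contains the two places where the absence of chords is used. Subsection \ref{s:conv} fixes conventions. Subsection \ref{s:two} treats two copies of $\Lambda$ at a finite distance. Subsection \ref{s:ff} treats wrapping for infinite time in the complement of $\Lambda$.

\subsection{Conventions}\label{s:conv}
The results are trivial for $n=1$, and a chord of a component of $\Lambda$ is a chord of $\Lambda$. We therefore take $n\ge2$ and $\Lambda$ connected. We write $\Lambda_t=R_t\Lambda$.

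A Liouville domain and its completion are denoted by the same letter $X$. The complement of the core is identified with $SY=(0,\infty)\times Y$ so that the Liouville form is $r\alpha$. For $B\subset Y$ we write $SB=(0,\infty)\times B$. Lagrangian submanifolds are exact and cylindrical at infinity, and $\pa L$ denotes the Legendrian boundary of $L$. A contact isotopy with Hamiltonian $h_s$ lifts to the flow of $rh_s$ on $SY$. In this way it acts on Lagrangian submanifolds contained in $SY$. Pairs whose Floer cohomology is taken are made disjoint at infinity by small perturbations, which we suppress.

If $\operatorname{char}\K=2$ we use ungraded Floer theory, with no orientation data. Otherwise we use $\Z_2$-gradings and oriented spin Lagrangian submanifolds. All categories are replaced by their idempotent complete pretriangulated hulls, and $\Hom^\ast$ denotes the total cohomology of a morphism complex.

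\subsection{Two copies joined by a cylinder}\label{s:two}
Let $0<\epsilon<b$, and assume that $\Lambda$ has no chord of length at most $2b+\epsilon$. Then $(t,x)\mapsto R_t(x)$ embeds $[-\epsilon,2b]\times\Lambda$ in $Y$. Choose an embedded arc $\gamma\subset(0,\infty)\times[0,b]$ which agrees with the rays $\{t=0,\ r\ge1\}$ and $\{t=b,\ r\ge1\}$ outside a compact set. Define
$$
V=\bigl\{(r,R_t(x))\colon (r,t)\in\gamma,\ x\in\Lambda\bigr\},\qquad K=R_{-\epsilon}V.
$$
The Liouville form restricts to $r\,dt$ on $V$. Thus $V$ is an exact Lagrangian submanifold with $\pa V=\Lambda_0\cup\Lambda_b$.

\begin{lma}\label{l:two}
The following hold.
\begin{itemize}
\item[(a)] $HF^\ast(V,K)\ne0$.
\item[(b)] The continuation map $HF^\ast(V,K)\to HF^\ast(R_sV,K)$ of the Reeb flow is an isomorphism for $0\le s<b-\epsilon$.
\item[(c)] $HW^\ast(V,K)=0$.
\end{itemize}
\end{lma}

\begin{proof}
For $-\epsilon<s<b-\epsilon$, the link $\pa R_sV=\Lambda_s\cup\Lambda_{b+s}$ is disjoint from $\pa K=\Lambda_{-\epsilon}\cup\Lambda_{b-\epsilon}$. By (W1), all continuation maps in this range are isomorphisms. For $s$ near $-\epsilon$ the group is $H^\ast(K)\ne0$. This proves (a) and (b).

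The submanifold $R_bV$ lies over $t\in[b,2b]$, and $K$ lies over $t\in[-\epsilon,b-\epsilon]$. They are therefore disjoint. The continuation element of the Reeb isotopy from $K$ to $R_bV$ is thus zero. It is also an isomorphism in $\W(X)$. Hence $K$ is a zero object, which proves (c).
\end{proof}

\subsection{Wrapping in the complement of $\Lambda$}\label{s:ff}
Assume now that $\Lambda$ has no chords at all. By the Legendrian neighbourhood theorem, the inclusion of $\Lambda$ extends to an embedding $e_0$ of a disk bundle $\{|p|\le\eta\}\subset T^\ast\Lambda$ into $Y$ with $e_0^\ast\alpha=p\,dq$. Put
$$
e(q,p,t)=R_t\bigl(e_0(q,p)\bigr),\qquad\text{so that}\qquad e^\ast\alpha=dt+p\,dq.
$$
The map $e$ is a local diffeomorphism, and it is injective on $\Lambda\times\R$. For $t_0<0<t_1$ we write
$$
B(\delta;t_0,t_1)=e\bigl(\{|p|<\delta,\ t_0<t<t_1\}\bigr).
$$
We call this set a {\em box} if $e$ embeds the closure of the indicated region. For fixed $t_0,t_1$ this holds for all sufficiently small $\delta$. After decreasing $\eta$ we have boxes
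$$
B_0=B\bigl(\tfrac\eta2;-\tfrac14,\tfrac14\bigr)\ \subset\ B_1=B(\eta;-1,1).
$$

Let $\A=\W(X,\Lambda)$ be the wrapped Fukaya category with stop $\Lambda$, and let $\F=\W(T^\ast(\Lambda\times[0,1]))$. For a box $B$, write $HW_B$ for the wrapped Floer cohomology in $SB$ with stop $\Lambda$. By (W3), the corresponding category is $\F$, and inclusions of boxes induce equivalences. The inclusion $SB_0\subset X$ induces a functor $i\colon\F\to\A$.

The Reeb cylinder $e(\Lambda\times\R)$ may accumulate on $\Lambda$. A long box must then be thin, and this is the only difficulty in the next lemma.

\begin{lma}\label{l:ff}
If $\Lambda$ has no Reeb chords, then $i\colon\F\to\A$ is fully faithful.
\end{lma}

\begin{proof}
Let $L,K\subset SB_0$ be Lagrangian submanifolds with boundaries disjoint from $\Lambda$. Let $f_\delta$, $0<\delta\le\delta_0$, be the Hamiltonians of Appendix \ref{A:flows}. They vanish exactly on $\Lambda$, and $f_\delta\ge f_{\delta_0}$. Let $a_s$ be the flow of $f_{\delta_0}$. On $Y-\Lambda$ it is the Reeb flow of $\alpha/f_{\delta_0}$, so (W2) gives
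\begin{equation}\label{e:colim}
HW^\ast_\A(L,K)=\varinjlim_T HF^\ast(a_TL,K).
\end{equation}

Fix $T$. Choose $\delta\le\delta_0$ so small that $B_3=B(2\delta;-1,2T+1)$ is a box, and put $B_2=B(2\delta;-1,1)$. Lemma \ref{l:squeeze}(b) gives a positive isotopy $L\leadsto L'$ and a negative isotopy $K\leadsto K'$ inside $SB_1$. Both avoid $\Lambda$ at infinity, and $L'$ and $K'$ lie over $\{|p|\le\delta,\ |t|\le\frac12\}$. Let $L'\leadsto L''$ be the flow of $2f_\delta$ for time $T$. By Lemma \ref{l:squeeze}(a), it stays in $SB_3$.

On $Y-\Lambda$ we have $2f_\delta>f_{\delta_0}$. By Lemma \ref{l:compare}, the isotopy $L\leadsto L'\leadsto L''$ is therefore homotopic, through positive isotopies which avoid the stop, to an isotopy which begins with $L\leadsto a_TL$. We obtain a commutative square of continuation maps
$$
\begin{CD}
HF^\ast(L,K) @>>> HF^\ast(a_TL,K)\\
@VVV @VVV\\
HF^\ast(L',K') @>>> HF^\ast(L'',K').
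\end{CD}
$$
The left map is defined inside $SB_1$, and the bottom map inside $SB_3$. We also have isomorphisms
$$
HW^\ast_{B_3}(L',K')\cong HW^\ast_{B_2}(L',K')\cong HW^\ast_{B_1}(L',K')\cong HW^\ast_{B_1}(L,K)\cong HW^\ast_{B_0}(L,K),
$$
all compatible with the maps to $HW^\ast_\A(L,K)$. Composing the right map of the square with these gives a sequence
\begin{equation}\label{e:sandwich}
HF^\ast(L,K)\to HF^\ast(a_TL,K)\to HW^\ast_{B_0}(L,K)\xrightarrow{\ i\ }HW^\ast_\A(L,K).
\end{equation}
In this sequence the composition of the first two maps and the composition of the last two maps are the canonical ones.

Since $T$ was arbitrary, \eqref{e:colim} and \eqref{e:sandwich} show that $i$ is surjective. Suppose that $i(x)=0$. After replacing $L$ by a wrapping of $L$ inside $SB_0$, we may represent $x$ in $HF^\ast(L,K)$. By \eqref{e:colim}, this representative vanishes in $HF^\ast(a_TL,K)$ for some $T$. Then $x=0$ by \eqref{e:sandwich}.
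\end{proof}

\section{Joining two copies of the filling}\label{S:join}
In this section $X$ is Weinstein and $\Lambda$ has no chords. In Subsection \ref{s:double} we describe the wrapped Fukaya category of the double of $X$ along $\Lambda$. In Subsection \ref{s:lift} we lift central elements to it.

\subsection{The double}\label{s:double}
Let $S$ be the Liouville sector obtained from $X$ by removing a standard neighbourhood of $\Lambda$. Its wrapped Fukaya category is $\A$. Let $X'$ be the union of two copies of $S$ which overlap in a collar $T^\ast(\Lambda\times[0,1])$. Equivalently, $X'$ is obtained from $X\sqcup X$ by attaching $T^\ast(\Lambda\times[0,1])$ along the two copies of $\Lambda$. A Morse function on $\Lambda$ decomposes this attachment into Weinstein handles, so $X'$ is Weinstein. Write
$$
\D=\W(X'),\qquad \W=\W(X).
$$

The two inclusions of the collar into $S$ differ by the reflection of $[0,1]$. By (W5), this reflection acts on $\F$ as the identity, up to a shift which we absorb into the second copy of $\A$. Thus (W4) gives
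\begin{equation}\label{e:pushout}
\D\simeq\A\sqcup_\F\A,
\end{equation}
where both functors $\F\to\A$ equal $i$.

\begin{lma}\label{l:double}
The functor $\F\to\D$ is fully faithful, and $\D/\F\simeq\W\times\W$. The two functors $\A\to\D$ induce the inclusions of the two factors on the quotients by $\F$.
\end{lma}

\begin{proof}
By \eqref{e:pushout}, a $\D$-module is a pair $(M_1,M_2)$ of $\A$-modules together with an equivalence of their restrictions to $\F$. Let $i_!$ be the left adjoint of restriction along $i$. By Lemma \ref{l:ff}, $i_!E$ restricts to $E$ for every $\F$-module $E$. The left adjoint of the restriction $\Mod\D\to\Mod\F$ is therefore $E\mapsto(i_!E,i_!E)$, and its unit is an equivalence. This proves the first statement.

Quotients commute with pushouts, and $\A/\F\simeq\W$ by (W4). This proves the other statements.
\end{proof}

We regard $\F$ as a subcategory of $\D$ and write $\pi_1,\pi_2\colon\D\to\W$ for the two quotient functors. Let
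$$
U=\Lambda\times T^\ast_{1/2}[0,1]\ \subset\ T^\ast(\Lambda\times[0,1])\ \subset\ X'.
$$
This is a connected non-compact Lagrangian submanifold. As an object of $\F$ it is a local system of rank one, see (W5). Lemma \ref{l:double} therefore gives
\begin{equation}\label{e:U}
\Hom^\ast_\D(U,U)=H^\ast(\Lambda)\ne0,\qquad \dim\Hom^\ast_\D(E,U)<\infty\quad\text{for all }E\in\F.
\end{equation}

\subsection{Lifting central elements}\label{s:lift}
Let $\W_j$ denote $\W$, viewed as a $\D$-bimodule through $\pi_j$. Since $\pi_j$ is a localization, we have $HH^\ast(\D,\W_j)=HH^\ast(\W)$ and $HH_\ast(\D,\W_j)=HH_\ast(\W)$. The bimodule map $\D\to\W_j$ thus induces a restriction map $\rho_j\colon HH^\ast(\D)\to HH^\ast(\W)$. If $z_G$ denotes the action of $z$ on an object $G$, then $\pi_j(z_G)=\rho_j(z)_{\pi_jG}$.

\begin{lma}\label{l:lift}
The maps $\rho_1$ and $\rho_2$ are surjective.
\end{lma}

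\begin{proof}
Both $\F\to\A\to\W$ and $\F\to\D\to\W\times\W$ are localization sequences. They give long exact sequences in Hochschild homology \cite{Ke}. Let $\pa\colon HH_\ast(\W)\to HH_{\ast-1}(\F)$ be the connecting map of the first. Each of the two functors $\A\to\D$ maps the first sequence to the second and is the identity on $\F$. The connecting map of the second sequence is therefore
$$
HH_\ast(\W)\oplus HH_\ast(\W)\to HH_{\ast-1}(\F),\qquad (x,y)\mapsto\pa x+\pa y.
$$
Hence $(x,-x)$ lifts to $HH_\ast(\D)$ for every $x$. In particular, both maps $\pi_{j\ast}\colon HH_\ast(\D)\to HH_\ast(\W)$ are surjective.

The Calabi--Yau property (W6) of $\D$ gives a commutative square
$$
\begin{CD}
HH^\ast(\D,\D) @>{\rho_j}>> HH^\ast(\D,\W_j)\\
@V{\cong}VV @VV{\cong}V\\
HH_{n-\ast}(\D,\D) @>{\pi_{j\ast}}>> HH_{n-\ast}(\D,\W_j).
\end{CD}
$$
Its bottom map is surjective, and hence so is $\rho_j$.
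\end{proof}

\section{Finiteness over the centre}\label{S:finite}
In Subsection \ref{s:koszul} we combine the finiteness condition with the results of Section \ref{S:join}. In Subsection \ref{s:homog} we verify the condition for homogeneous spaces.

\subsection{Koszul objects}\label{s:koszul}
Let $w$ be an even Hochschild cohomology class of a category. (In the ungraded case every class counts as even.) For an object $G$, let $G\kos w$ denote the cone of $w_G\colon G\to G$.

\begin{lma}\label{l:koszul}
Let $N$ be another object.
\begin{itemize}
\item[(a)] If $w_N=0$, then $\dim\Hom^\ast(G\kos w,N)=2\dim\Hom^\ast(G,N)$.
\item[(b)] The class $w^2$ annihilates $\Hom^\ast(N,G\kos w)$. If a class $v$ annihilates $\Hom^\ast(N,G)$, then $v^2$ annihilates $\Hom^\ast(N,G\kos w)$.
\end{itemize}
\end{lma}

\begin{proof}
On $\Hom^\ast(G,N)$, precomposition with $w_G$ equals postcomposition with $w_N$. In case (a), the long exact sequence of the cone therefore breaks into short exact sequences.

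For (b), the module $\Hom^\ast(N,G\kos w)$ is an extension of the kernel of $w$ on $\Hom^\ast(N,G)$ by its cokernel. Both are annihilated by $w$ and by $v$.
\end{proof}

\begin{lma}\label{l:proper}
Assume that $X$ is finite over its centre and that $\Lambda$ has no chords. Then $\Hom^\ast_\D(G,U)$ is finite dimensional for every $G\in\D$.
\end{lma}

\begin{proof}
Let $z_1,\dots,z_m$ generate the algebra $R\subset HH^\ast(\W)$ of the finiteness condition. Replacing them by their squares preserves the condition, so we may take them even. Then $R$ is commutative and Noetherian. It follows that $\Hom^\ast_\W(N,N')$ is a finitely generated $R$-module for all $N,N'\in\W$.

By Lemma \ref{l:lift}, there are even classes $z_{jl}\in HH^\ast(\D)$ with $\rho_j(z_{jl})=z_l$, for $j=1,2$ and $l=1,\dots,m$. By \eqref{e:U}, the algebra $\Hom^\ast_\D(U,U)$ is finite dimensional. We may thus choose non-zero polynomials $p_{jl}$ in one variable such that the classes $w_{jl}=p_{jl}(z_{jl})$ act as zero on $U$.

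Given $G$, let $G'$ be obtained by applying the $2m$ operations $\kos w_{jl}$ one after another. By Lemma \ref{l:koszul}(a), it suffices to show that $\Hom^\ast(G',U)$ is finite dimensional.

Fix $j$ and $N\in\W$. The object $\pi_jG'$ is the iterated cone of the classes $\rho_j(w_{j'l})$ on $\pi_jG$, and $\rho_j(w_{jl})=p_{jl}(z_l)$. By Lemma \ref{l:koszul}(b), the finitely generated $R$-module $\Hom^\ast_\W(N,\pi_jG')$ is annihilated by a power of $p_{jl}(z_l)$ for every $l$. The quotient of $R$ by these powers is finite dimensional. Hence
\begin{equation}\label{e:fin}
\dim\Hom^\ast_\W(N,\pi_jG')<\infty.
\end{equation}

Consider the localization triangle of $G'$ in $\Mod\D$,
$$
E\longrightarrow G'\longrightarrow P.
$$
Here $E$ belongs to the localizing subcategory generated by $\F$, and
$$
\Hom^\ast(N,P)=\bigoplus_{j=1}^2\Hom^\ast_\W(\pi_jN,\pi_jG'),\qquad N\in\D.
$$
By \eqref{e:fin}, the module $P$ has finite dimensional values. By (W6), it is compact, and $\Hom^\ast(U,P)$ is the linear dual of $\Hom^\ast(P,U)$ up to a shift. Since $\pi_jU=0$, we have $\Hom^\ast(U,P)=0$. Hence $\Hom^\ast(P,U)=0$, and
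$$
\Hom^\ast(G',U)\cong\Hom^\ast(E,U).
$$
Finally, $E$ is compact because $G'$ and $P$ are. A compact object of the localizing subcategory generated by $\F$ belongs to $\F$. So $\Hom^\ast(E,U)$ is finite dimensional by \eqref{e:U}.
\end{proof}

\subsection{Homogeneous spaces}\label{s:homog}

\begin{lma}\label{l:homog}
Let $Q$ be a closed manifold which is homotopy equivalent to $G/H$, where $G$ is a compact connected Lie group and $H$ is a closed subgroup. Then $T^\ast Q$ is finite over its centre with coefficients in $\Z_2$.
\end{lma}

\begin{proof}
By (W5), $\W(T^\ast Q)$ is the category of compact local systems on $G/H$. It is generated by one object, a cotangent fibre, with endomorphism algebra $H_\ast(\Omega(G/H))$.

A loop $g_s$ in $G$ based at the identity gives a loop $g_sx$ at every point $x\in G/H$. Parallel transport along these loops defines a map from $\Omega G$ to the automorphisms of the identity functor on local systems. We obtain a map
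$$
H_\ast(\Omega G)\to HH^{-\ast}(\W(T^\ast Q)).
$$
The resulting action on the cotangent fibre is given by the algebra map $H_\ast(\Omega G)\to H_\ast(\Omega(G/H))$ induced by the projection.

The algebra $H_\ast(\Omega G)$ is commutative and finitely generated \cite{Bo}, and hence Noetherian. The homotopy fibre sequence $\Omega G\to\Omega(G/H)\to H$ is a principal $\Omega G$-fibration over a finite complex. The cell filtration of $H$ gives a spectral sequence of $H_\ast(\Omega G)$-modules which converges to $H_\ast(\Omega(G/H))$. Its first page is free of finite rank. Thus $H_\ast(\Omega(G/H))$ is finitely generated over $H_\ast(\Omega G)$. We take for $R$ the algebra generated by the images of finitely many generators of $H_\ast(\Omega G)$.
\end{proof}

\section{Proofs}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{t:centre}]
Suppose that $\Lambda$ has no chords for some contact form. Then $U$ is a connected non-compact exact Lagrangian submanifold of the Weinstein manifold $X'$. By \eqref{e:U}, it is a non-zero object of $\W(X')$. By Lemma \ref{l:proper}, $HW^\ast(G,U)$ is finite dimensional for every $G$. This contradicts (W7).
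\end{proof}

\begin{proof}[Proof of Corollary \ref{c:examples}]
A finite cover of $Q$ induces a finite cover of its cosphere bundle. The preimage of $\Lambda$ is a closed Legendrian submanifold, and its chords for the pulled back contact form project to chords of $\Lambda$. Thus (a) follows from Lemma \ref{l:homog} and Theorem \ref{t:centre} with $\K=\Z_2$.

In (b) the variety is $X=M-D$, where $M$ is smooth and projective and $D$ is an anticanonical simple normal crossings divisor which supports an ample divisor. Take $\K$ of characteristic zero. Pomerleano \cite{Po} proves that $SH^0(X)$ is a finitely generated algebra, and that the wrapped Floer cohomology of any two Lagrangian branes is a finitely generated module over it. So Theorem \ref{t:centre} applies with $R=SH^0(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:loop}]
Take $\K=\Z_2$ and put $\ell=\int_0^1\max h_s\,ds$. Suppose that $\Lambda$ has no chord of length at most $2\ell$. The set of chord lengths is closed, so there are $b>\epsilon>0$ such that $\ell<b-\epsilon$ and $\Lambda$ has no chord of length at most $2b+\epsilon$. Let $V$ and $K$ be as in Subsection \ref{s:two}.

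Since $V\subset SY$, the lift of $\phi_s$ moves $V$ through a positive {\em loop} of Lagrangian submanifolds of $X$. Let
$$
\kappa\colon HF^\ast(V,K)\to HF^\ast(V,K)
$$
be its continuation map. The infinite iterate of the loop is cofinal by (W2). Hence
\begin{equation}\label{e:kappa}
HW^\ast(V,K)=\varinjlim\Bigl(HF^\ast(V,K)\xrightarrow{\kappa}HF^\ast(V,K)\xrightarrow{\kappa}\cdots\Bigr).
\end{equation}

Choose a smooth function $c$ on $[0,1]$ with $c(0)=0$, $c'(s)>\max h_s$, and $c(1)<b-\epsilon$. By Lemma \ref{l:compare}, the isotopy $R_{c(s)}V$ is homotopic through positive isotopies to one which begins with the loop $\phi_sV$. Its continuation map therefore factors through $\kappa$. This continuation map is an isomorphism by Lemma \ref{l:two}(b), so $\kappa$ is injective. Lemma \ref{l:two}(a) and \eqref{e:kappa} now give $HW^\ast(V,K)\ne0$. This contradicts Lemma \ref{l:two}(c).
\end{proof}

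\appendix

\section{Two constructions of contact isotopies}\label{A:flows}
The first lemma is a standard comparison of flows. Homotopies of isotopies fix their endpoints.

\begin{lma}\label{l:compare}
Let $g_s$ and $g_s'$, $0\le s\le1$, be contact isotopies of $Y$ which start at the identity and preserve an open set $\Omega$. Assume that their Hamiltonians satisfy $0<h_s<h_s'$ on $\Omega$. Let $L_s\subset SY$ be a positive or constant isotopy with $\pa L_s\subset\Omega$. Then the concatenation of $L_s$ with $g'_sL_1$ is homotopic, through positive isotopies with boundary in $\Omega$, to an isotopy which begins with $g_sL_0$.
\end{lma}

\begin{proof}
The lift of $k_s=g_s^{-1}g_s'$ has Hamiltonian $(rh'_s-rh_s)\circ g_s$, so $k_s$ is positive on $\Omega$. Contactomorphisms preserve positivity. Hence the family
$$
(s_1,s_2,s_3)\mapsto g_{s_1}k_{s_2}L_{s_3},\qquad (s_1,s_2,s_3)\in[0,1]^3,
$$
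is positive in each variable. (Omit $s_3$ if $L_s$ is constant.) The given concatenation is the path which first increases $s_3$ and then increases $s_1=s_2$. Increasing paths across the cube form a convex set. So this path is homotopic, through increasing paths, to one which first increases $s_1$.
\end{proof}

For the second lemma we use the notation of Subsection \ref{s:ff}. Let $\chi\colon[0,\infty)\to[0,1]$ be smooth and non-decreasing, with $\chi^{-1}(0)=\{0\}$ and with $\chi=1$ on $[1,\infty)$. Put $\delta_0=\min\{\eta/4,1/8\}$. For $0<\delta\le\delta_0$ define
$$
f_\delta=\chi\bigl((t^2+|p|^2)/\delta^2\bigr)\quad\text{on }B_1,\qquad f_\delta=1\quad\text{on }Y-B_1.
$$
The function $f_\delta$ vanishes to second order on $\Lambda$, so its flow fixes $\Lambda$. It equals $1$ outside $O=\{t^2+|p|^2\le\delta^2\}\subset B_1$.

\begin{lma}\label{l:squeeze}
Let $0<\delta\le\delta_0$.
\begin{itemize}
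\item[(a)] Suppose that $B(2\delta;-1,\tau+1)$ is a box. Then the flow of $f_\delta$ for time at most $\tau$ takes $\{|p|\le\delta,\ |t|\le\frac12\}$ into $\{|p|\le\delta,\ -\frac12\le t\le\tau+\frac12\}$.
\item[(b)] There is a contact isotopy of $Y$ which fixes $\Lambda$, is positive along the trajectories of $B_0-\Lambda$, and moves $B_0$ within $B_1$ into $\{|p|\le\delta,\ |t|\le\frac12\}$. There is also a negative isotopy with these properties.
\end{itemize}
\end{lma}

\begin{proof}
Outside $O$ the flow of $f_\delta$ is the Reeb flow, which preserves $|p|$ and increases $t$ at unit speed. The set $O$ is contained in the initial region, and it meets the long box only in the obvious way because the box is embedded. This proves (a).

For (b), choose a smooth non-increasing function $h(t)$ with $h=1$ for $t\le\frac14$, $h>0$ for $t<\frac12$, and $h=0$ for $t\ge\frac12$. Put
$$
Z=\bigl\{|p|\le\tfrac\eta2,\ -\tfrac14\le t<\tfrac12\bigr\}.
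$$
Take a Hamiltonian supported in $B_1$ which equals $h(t)f_\delta$ near the closure of $Z$. It is positive on $Z-\Lambda$, and its flow fixes $\Lambda$. On $Z-O$ its contact vector field is
$$
h(t)\,\pa_t+h'(t)\,p\,\pa_p.
$$
Along this field $t$ increases, $|p|$ does not increase, and $|p|/h(t)$ is constant. Hence $Z$ and $Z\cap\{|p|\le\delta\}$ are both forward invariant.

Consider a trajectory which starts in $B_0$ with $|p|>\delta$. It keeps $|p|$ constant until $t=\frac14$, so it never meets $O$. It therefore satisfies $\dot t=h(t)$ and $|p|\le\frac\eta2h(t)$. Thus $t\to\frac12$ and $|p|\to0$, uniformly in the starting point. The flow for a sufficiently long time is the required positive isotopy. The negative one is obtained from the symmetry $(p,t)\mapsto(-p,-t)$ of $B_1$, which reverses $\alpha$.
\end{proof}

\section{Wrapped Fukaya categories}\label{A:wrapped}
We state the known results used above. As in \cite{Ga2}, we identify the standard models of the wrapped Fukaya category. In characteristic $2$ the statements are used with gradings and orientation data omitted. This is needed only to include non-orientable $\Lambda$.

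\subsection{Continuation and wrapping}
The following facts are from \cite[Sections 2 and 3]{GPS1} and \cite{GPS2}.

\smallskip\noindent{\bf (W1)}
A positive isotopy $L\leadsto L'$ has a continuation element in $HF^\ast(L',L)$. It induces maps $HF^\ast(L,K)\to HF^\ast(L',K)$, and a negative isotopy of $K$ acts similarly. These maps commute with each other, respect concatenation, and are unchanged under homotopies through positive (respectively negative) isotopies. They are isomorphisms if the moving submanifold stays disjoint from the fixed one at infinity. If $L^+$ is a small positive push-off of $L$, then $HF^\ast(L^+,L)\cong H^\ast(L)$.

\smallskip\noindent{\bf (W2)}
Let $\mathfrak f\subset Y$ be a stop, possibly empty. The group $HW^\ast(L,K)$ in $\W(X,\mathfrak f)$ is the direct limit of $HF^\ast(L',K)$ over positive isotopies $L\leadsto L'$ which avoid $\mathfrak f$. The continuation elements of such isotopies are isomorphisms in $\W(X,\mathfrak f)$. An isotopy $L_s$, $s\ge0$, is cofinal if
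$$
\int_0^\infty\min_{\pa L_s}\alpha'(\pa_s\pa L_s)\,ds=\infty
$$
for some contact form $\alpha'$ on $Y-\mathfrak f$.

\smallskip\noindent{\bf (W3)}
An inclusion of stopped Liouville sectors preserves Floer cohomology and continuation elements, and it induces a functor of wrapped Fukaya categories. This functor is an equivalence if the inclusion can be deformed to the identity. For a box $B$, the cone $SB$ is exhausted by standard neighbourhoods of the stop $\Lambda$, which are sectors of the form $T^\ast\Lambda\times\C_{\operatorname{Re}\ge0}$. With this stop their category is $\F$. The inclusions between them, including those which come from inclusions of boxes, are of the kind just described.

\subsection{Gluing}

\smallskip\noindent{\bf (W4)} \cite[Section 1]{GPS2}.
{\em Stop removal.} The category $\W(X)$ is the quotient of $\W(X,\Lambda)$ by the linking disks of $\Lambda$. These are the images of the cotangent fibres, which generate $\F$.
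{\em Pushout formula.} Suppose that a Liouville manifold is the union of two Weinstein sectors which overlap in $F\times T^\ast[0,1]$, with $F$ Weinstein. Then its wrapped Fukaya category is the homotopy pushout of their categories over $\W(F\times T^\ast[0,1])$.

\smallskip\noindent{\bf (W5)} \cite{Ab,GPS3}.
Let $M$ be a compact connected manifold, possibly with boundary, and spin if $\operatorname{char}\K\ne2$. Then $\W(T^\ast M)$ is equivalent to the category of compact local systems of complexes on $M$, naturally with respect to diffeomorphisms. It is generated by a cotangent fibre, whose endomorphism algebra is $C_{-\ast}(\Omega M)$. For $M=\Lambda\times[0,1]$, the conormal of $\Lambda\times\{\frac12\}$ is a local system of rank one.

\subsection{Duality}

\smallskip\noindent{\bf (W6)} \cite{Ga1,CDGG}, see also \cite[Section 3]{Ga2}.
The wrapped Fukaya category $\D$ of a Weinstein $2n$-manifold is smooth and weakly Calabi--Yau of dimension $n$. In particular there are isomorphisms $HH^\ast(\D,\mathcal M)\cong HH_{n-\ast}(\D,\mathcal M)$, natural in the bimodule $\mathcal M$.

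We use two formal consequences for a module $P$ with finite dimensional values. First, $P$ is compact, by smoothness. Second, $\Hom(P,N)\simeq P^\vee\otimes_\D N[-n]$ for every module $N$. Hence $\Hom^\ast(N,P)$ is the linear dual of $\Hom^\ast(P,N)$, up to a shift.

\smallskip\noindent{\bf (W7)} \cite[Main Theorem (2)]{Ga2}.
Let $L$ be an exact Lagrangian submanifold of a Weinstein manifold of positive dimension, and assume that all components of $L$ are non-compact. Then either $L$ is zero in the wrapped Fukaya category, or there are objects $G$ and $G'$ such that $HW^\ast(G,L)$ and $HW^\ast(L,G')$ are infinite dimensional.

\begin{thebibliography}{99}

\bibitem{Ab} M. Abouzaid, {\em On the wrapped Fukaya category and based loops}, J. Symplectic Geom. {\bf 10} (2012).

\bibitem{Ar} V. I. Arnold, {\em First steps in symplectic topology}, Russian Math. Surveys {\bf 41} (1986).

\bibitem{BIK} D. Benson, S. Iyengar, H. Krause, {\em Local cohomology and support for triangulated categories}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008).

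\bibitem{Bo} R. Bott, {\em The space of loops on a Lie group}, Michigan Math. J. {\bf 5} (1958).

\bibitem{BCS} F. Bro\'ci\'c, D. Cant, E. Shelukhin, {\em The chord conjecture for conormal bundles}, preprint (2024).

\bibitem{CHK} D. Cant, J. Hedicke, E. Kilgore, {\em Extensible positive loops and vanishing of symplectic cohomology}, arXiv:2311.18267.

\bibitem{CCD} B. Chantraine, V. Colin, G. Dimitroglou Rizell, {\em Positive Legendrian isotopies and Floer theory}, Ann. Inst. Fourier {\bf 69} (2019).

\bibitem{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, {\em Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, arXiv:1712.09126.

\bibitem{Ci} K. Cieliebak, {\em Handle attaching in symplectic homology and the chord conjecture}, J. Eur. Math. Soc. {\bf 4} (2002).

\bibitem{Ek} T. Ekholm, {\em Rational symplectic field theory over $\Z_2$ for exact Lagrangian cobordisms}, J. Eur. Math. Soc. {\bf 10} (2008).

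\bibitem{Ga1} S. Ganatra, {\em Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv:1304.7312.

\bibitem{Ga2} S. Ganatra, {\em Categorical non-properness in wrapped Floer theory}, arXiv:2104.06516.

\bibitem{GPS1} S. Ganatra, J. Pardon, V. Shende, {\em Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 131} (2020).

\bibitem{GPS2} S. Ganatra, J. Pardon, V. Shende, {\em Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. {\bf 37} (2024).

\bibitem{GPS3} S. Ganatra, J. Pardon, V. Shende, {\em Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. {\bf 199} (2024).

\bibitem{HSW} M. Hu, V. Shende, D. Wang, {\em A proper dg algebra which does not cogenerate}, arXiv:2609.34193.

\bibitem{HT} M. Hutchings, C. H. Taubes, {\em Proof of the Arnold chord conjecture in three dimensions}, I, Math. Res. Lett. {\bf 18} (2011); II, Geom. Topol. {\bf 17} (2013).

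\bibitem{Ke} B. Keller, {\em On the cyclic homology of exact categories}, J. Pure Appl. Algebra {\bf 136} (1999).

\bibitem{Mo} K. Mohnke, {\em Holomorphic disks and the chord conjecture}, Ann. of Math. {\bf 154} (2001).

\bibitem{Po} D. Pomerleano, {\em Intrinsic mirror symmetry and categorical crepant resolutions}, arXiv:2103.01200.

\bibitem{Ri} A. Ritter, {\em Topological quantum field theory structure on symplectic cohomology}, J. Topol. {\bf 6} (2013).

\bibitem{SS} N. Snashall, \O. Solberg, {\em Support varieties and Hochschild cohomology rings}, Proc. London Math. Soc. {\bf 88} (2004).

\bibitem{Zh} Z. Zhou, {\em On the minimal symplectic area of Lagrangians}, J. Symplectic Geom. {\bf 20} (2022).

\end{thebibliography}
\end{document}
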